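\documentclass[oneside]{amsbook}
\usepackage{a4wide,amssymb,mathrsfs}

\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\def\A{{\mathscr A}}
\def\D{{\mathscr D}}
\def\L{{\mathscr L}}
\def\fD{{\mathfrak D}}
\def\E{{\mathrm E}}
\def\FF{{\mathbb F}}
\def\ZZ{{\mathbb Z}}
\def\Sph{{\mathbb S}}
\def\alg{{\mathrm{alg}}}
\def\RG{{\mathrm R\Gamma}}
\let\ox\otimes
\let\th\vartheta
\let\ph\varphi
\let\le\leqslant
\let\ge\geqslant
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Der}{Der}
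\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\im}{im}

\begin{document}
\frontmatter

\title{The $\E_{2p-1}$-term of the Adams spectral sequence at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an odd prime $p$ we determine the Adams differentials $d_r$, $r\le2p-2$, algebraically from $BP_*BP$, in all stems and filtrations. This is the whole range in which the Adams filtered sphere has a model over the integers. For $r\le p-2$ the differentials are those of the algebraic Novikov spectral sequence, and for $r=p-1$ we give the correction term by a closed formula.
\end{abstract}

\maketitle
\tableofcontents

\chapter*{Introduction}

The Adams spectral sequence approximates the stable homotopy groups of spheres by a sequence of terms $\E_2,\E_3,\E_4,\dots$, of which the first,
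$$
\E_2=\Ext_\A(\FF_p,\FF_p),
$$
depends only on the Steenrod algebra $\A$. One would like such an algebraic description for each of the later terms. Baues and Jibladze \cite{BJ} obtained one for $\E_3$ from the algebra of secondary cohomology operations. That algebra is a differential algebra, which Baues \cite{Baues} had characterized by an existence and a uniqueness theorem. Nassau \cite{Nassau} found a smaller model for $p=2$ and proposed a variant based on $BP$ for odd $p$. Chua \cite{Chua} computed $d_2$ for $p=2$ up to stem 140. He also showed that the term $\E_{n+1}$ is governed by an $n$-ary Steenrod algebra or, alternatively, by a commutative ring spectrum $\Gamma\Sph/\tau^n$, the Adams filtered sphere truncated after $n$ steps. To our knowledge no algebraic model has been given for any $n\ge3$.

A second source of information is the algebraic Novikov spectral sequence. For odd $p$ it has the same $\E_2$-term, which splits into summands indexed by a cohomological degree $f$ and a polynomial degree $k$. Its differentials $d_r^\alg$ raise $f$ by $1$ and $k$ by $r-1$. By work of Novikov and Miller, $d_2$ agrees with $d_2^\alg$ modulo summands with larger $f$; see \cite{Miller}. Using the motivic method of Gheorghe, Wang and Xu \cite{GWX}, X.~Wang and Zhang \cite{WZ} proved that $d_r$ and $d_r^\alg$ agree on classes with $f<2p-2$ and $r+k\le2p-2$. These are classes of bounded Adams filtration.

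In this paper $p$ is odd and there is no restriction on stem or filtration. We filter the cobar construction of $BP_*BP$ by the powers of $I=(p,v_1,v_2,\dots)$ and let $B$ be its Rees algebra modulo $\tau^n$. A \emph{realization} of $B$ is a cosimplicial $E_\infty$ differential graded algebra with homology $B$. We prove that for $n\le p-2$ every realization is formal, while for $p-1\le n\le2p-2$ there is, up to rescaling, exactly one realization which is not formal. It is obtained from a resolution $(\tilde B,D_0)$ of $B$ by choosing a cocycle $D_1$ which generates a group of order $p$ and solving successively the linear equations
$$
[D_0,D_m]=-\sum_{0<i<m}D_iD_{m-i},\qquad m\ge2.
$$
Our main result, Theorem \ref{main}, is the equivalence of $E_\infty$-rings
$$
\Gamma\Sph/\tau^n\simeq\Tot(\tilde B,\,D_0+D_1+D_2+\cdots),\qquad n\le2p-2,
$$
where $D_m=0$ for $m\ge1$ if $n\le p-2$. Thus all $d_r$ with $r\le2p-2$, and hence $\E_{2p-1}$, are determined by $BP_*BP$. In the first half of this range we obtain closed formul\ae\ (Theorem \ref{formula}):
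$$
d_r=d_r^\alg\quad(r\le p-2),\qquad d_{p-1}=d_{p-1}^\alg+\partial .
$$
Here $\partial$ is an explicit Yoneda product which raises $f$ by $2p-1$ and lowers $k$ by $p$.

Both bounds are optimal for the ring $\Gamma\Sph/\tau^n$. It is not equivalent to the formal model once $n\ge p-1$, and it is not a $\ZZ$-algebra at all once $n\ge2p-1$. So $2p-2$ is the natural limit for differential graded methods. For $p=2$ this number is $2$, the case treated in \cite{Baues,BJ}. For $p=3$ we also exhibit a differential $d_2$ which is not of Novikov type. We obtain nothing new for $p=2$ or for $r\ge2p-1$. For $p\le r\le2p-2$ our description is recursive and not a closed formula, and we have not implemented it.

The method is obstruction theory for $E_\infty$-algebras in the manner of Goerss and Hopkins, in the filtered form due to Pstr\k{a}gowski and VanKoughnett \cite{PV}. Perturbing the differential of a bigraded resolution is an idea of Halperin and Stasheff \cite{HS}. Sparseness is used as in the algebraicity theorems of Bousfield and Franke, see \cite{PP}, and the Rees algebra occurs as the homotopy of synthetic $BP$ in \cite{BJM}. What makes the argument work here is that the Rees grading, together with the truncation, leaves only two pieces of the cotangent complex in play.

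Chapter \ref{real} defines realizations. Chapter \ref{ext} computes the two kinds of $\Ext$-groups which come from those two pieces. Chapter \ref{exun} proves existence and uniqueness. Chapter \ref{adams} compares the result with the Adams spectral sequence.

\mainmatter

\chapter{Realizations of the Rees algebra of $BP$}\label{real}

We introduce the operator $\partial$, the Rees algebra $B$, and the invariant $\delta$ of a realization of $B$. Throughout, $p$ is an odd prime, $q=2p-2$, spectra are $p$-local, and $H_*$ is homology mod $p$. Complexes and algebras are regarded as objects of the usual $\infty$-categories, and cotangent complexes are those of $E_\infty$-algebras.

\section{The comodule $V$ and the operator $\partial$}

Let $P=\FF_p[\xi_1,\xi_2,\dots]$ be the polynomial part of the dual Steenrod algebra $\A_*$. Let $V$ be the $P$-comodule with basis $a_0,a_1,\dots$, where $|a_i|=|\xi_i|=2p^i-2$, and coaction
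$$
a_i\mapsto\sum_{0\le j\le i}\xi_{i-j}^{p^j}\ox a_j .
$$
Put $Q=\bigoplus_kS^kV=\FF_p[a_0,a_1,\dots]$. For a $P$-comodule $M$ one has \cite[4.4.3]{Ravenel}
\begin{equation}\label{ce}
\Ext_{\A_*}^{s,t}(\FF_p,M)\cong\bigoplus_{f+k=s}\Ext_P^{f,t-k}(\FF_p,M\ox S^kV).
\end{equation}
Let $V^{(1)}\subset S^pV$ be the span of the $p$-th powers and let $U=V/\FF_pa_0$. The map $a_i^p\mapsto a_{i+1}$ is an isomorphism $V^{(1)}\cong U$ raising degree by $q$. Hence
\begin{equation}\label{hseq}
0\to\FF_p\to V\to U\to0
\end{equation}
defines a class $h\in\Ext^1_P(V^{(1)},\FF_p)$ of internal degree $q$.

Let $C_*=C_*(\Sigma_p;V^{\ox p})$ be the bar complex computing group homology. Its $H_0$ is $S^pV$. The non-diagonal basis tensors have stabilizers of order prime to $p$, so
\begin{equation}\label{sigmap}
H_i(C_*)=H_i(\Sigma_p;\FF_p)\ox V^{(1)}\qquad(i>0).
\end{equation}
For $0<i\le q$ the group $H_i(\Sigma_p;\FF_p)$ is $\FF_p$ if $i=q-1,q$ and zero otherwise. We thus have an exact sequence of comodules
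$$
0\to V^{(1)}\to C_{q-1}/\im C_q\to C_{q-2}\to\dots\to C_0\to S^pV\to0,
$$
whose class we denote by $\kappa\in\Ext_P^q(S^pV,V^{(1)})$.

\begin{Definition}\label{partial}
Let $\Delta$ be the diagonal of $Q$ for which $V$ is primitive. The operator
$$
\partial:\Ext_P^{f,t}(\FF_p,M\ox S^kV)\to\Ext_P^{f+2p-1,t+q}(\FF_p,M\ox S^{k-p}V)
$$
is induced by the following composite in the derived category of comodules:
$$
S^kV\xrightarrow{\ \Delta\ }S^{k-p}V\ox S^pV\xrightarrow{1\ox\kappa}S^{k-p}V\ox V^{(1)}[q]\xrightarrow{1\ox h}S^{k-p}V[q+1].
$$
\end{Definition}

Under \eqref{ce} the operator $\partial$ has the bidegree of the Adams differential $d_{p-1}$.

\section{The Rees algebra}

Call a connective homotopy commutative ring spectrum $Y$ of finite type \emph{admissible} if $H_0Y=\FF_p$, the homology $H_*Y$ lies in degrees divisible by $q$, and the Thom map $H_*Y\to P$ is onto. The main example is $BP$. By the Milnor--Moore theorem \cite[A1.1.17]{Ravenel}, $H_*Y$ is then an extended $P$-comodule.

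Put $H^s=H_*(Y^{\ox(s+1)})$. For a bounded below $P$-comodule $M$ put
$$
M^s=\Prim(H^s\ox M),\qquad O^s=\Prim H^s .
$$
Then $M^\bullet$ is a cosimplicial $O^\bullet$-module.

Let $F^k$ be the Adams filtration of the cosimplicial ring $\Pi^\bullet=\pi_*(Y^{\ox(\bullet+1)})$, with $F^k=\Pi^\bullet$ for $k\le0$. By \eqref{ce} the Adams spectral sequence of $Y^{\ox(s+1)}$ lies in stems divisible by $q$. So it collapses, and $F^k/F^{k+1}=(S^kV)^\bullet$. For $Y=BP$, the ring $\Pi^\bullet$ is the cobar construction of $BP_*BP$ and $F^k=I^k$.

\begin{Definition}
Fix $n\ge1$. Put $K_m=\ZZ_{(p)}[\tau]/\tau^m$ and $K=K_n$. The \emph{truncated Rees algebra} is the cosimplicial commutative $K$-algebra
$$
B(Y)=\bigoplus_{k\in\ZZ}F^k/F^{k+n},
$$
where $\tau$ acts by the inclusions $F^{k+1}\subset F^k$. A homogeneous element has a \emph{stem} $t=qu$, a \emph{Rees degree} $k$, and a \emph{weight} $w=t+k$. We write $B=B(BP)$.
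\end{Definition}

Since $\tau$ is a non-zero-divisor on $\bigoplus F^k$, the derived base change of $B(Y)$ to $K_m$, $m\le n$, is $B(Y)/\tau^m$. We put $G=B(Y)/\tau=Q^\bullet$ and write $G_k$ for its part in Rees degree $k$.

\begin{Lemma}\label{cart}
Let $\ph:Y\to Y'$ be a ring map of admissible spectra, and mark by a prime the objects formed with $Y'$.
\begin{enumerate}
\item The functor $M\mapsto M^\bullet$ is exact and preserves tensor products. Each $M^s$ is free over $O^s$, and $M^s\ox_{O^s}O^{s'}\cong M^{s'}$ for each operator $[s]\to[s']$. In particular $G=\Sym_O(V^\bullet)$.
\item $\RHom_{O^\bullet}(M^\bullet,N'^\bullet)\simeq\RHom_P(M,N)$.
\item The map $B(Y)\to B(Y')$ is an isomorphism on cosimplicial cohomology.
\end{enumerate}
\end{Lemma}

\begin{proof}
The comodule $H^s\ox M$ is extended, which gives exactness. The other claims in (1) hold for $M=\FF_p$, and they follow in general by filtering $M$ by degree.

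By (1), the left side of (2) is the totalization of $\Hom_{O^s}(M^s,N'^s)$. The natural map to this group from $\Hom_P(M,H'^s\ox N)$ is an isomorphism, again by filtering $M$. Now $H'^\bullet\ox N$ is an injective resolution of $N$, and (2) follows. In particular $G$ and $G'$ both have cohomology $\Ext_P(\FF_p,Q)$, which gives (3).
\end{proof}

\section{Realizations and their invariant}\label{invariant}

\begin{Definition}
A \emph{realization} of $B(Y)$ is a cosimplicial $E_\infty$-algebra $R$ in weight graded complexes of $K$-modules, together with an isomorphism of cosimplicial $K$-algebras $\pi_*R\cong B(Y)$. Under this isomorphism the homological degree is the stem. The \emph{formal} realization is $B(Y)$ with zero differential.
\end{Definition}

For $m\le n$ the algebra $R\ox_KK_m$ has homology $B(Y)/\tau^m$. Put $C_m=\Tot(R\ox_KK_m)$. The cofibre sequences
$$
\tau^{m-1}C_1\to C_m\to C_{m-1}
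$$
define the \emph{spectral sequence of $R$}, with terms $\E_2,\dots,\E_{n+1}$. Here $\E_2=\pi_*C_1$, a class survives to $\E_r$ if it lifts to $C_{r-1}$, and $d_r$ is the boundary of a lift. For the formal realization of $B$ this is by definition the algebraic Novikov spectral sequence.

Consider the Whitehead filtration $(\tau_{\ge qu}R)_{u\in\ZZ}$, and desuspend its $u$-th term $qu$ times. This regrading is symmetric monoidal, since $q$ is even and we work over $\ZZ$. We obtain a connective algebra $WR$ over the polynomial ring $K[\th]$, bigraded by $(u,k)$ with $k=w-qu$. The class $\th$ is the structure map of the filtration. It has homological degree $q$ and bidegree $(-1,q)$. We have
$$
\pi_*WR=B(Y)[\th],\qquad WR\ox_{K[\th]}K=B(Y),
$$
where $B(Y)$ now sits in homological degree $0$. The quotients $WR/\th^m$ form the Postnikov tower of $WR$, so each map $WR/\th^{m+1}\to WR/\th^m$ is a square zero extension \cite[7.4.1.28]{HA}. One recovers $R$ from $WR$ by undoing the regrading and passing to the colimit of the filtration.

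\begin{Definition}
For a bigraded $B$-module $N$ and $m\ge1$, let
$$
\fD_m(N)=\Der_K(B,\Sigma^{qm+1}\th^mN)=\Map_B(L_{B/K},\Sigma^{qm+1}\th^mN)
$$
be the spectrum of derivations, formed in cosimplicial bigraded modules. Here $\th^mN$ is $N$ with bidegrees shifted by $(-m,qm)$. Put $\D_n=\pi_0\fD_1(B)$.

For a realization $R$ of $B$, the \emph{invariant} $\delta(R)\in\D_n$ is the class of $WR/\th^2\to B$ as a square zero extension of $K$-algebras. The same definition applies with $B(Y)$ in place of $B$.
\end{Definition}

\chapter{$\Ext$-groups of the comodule $V$}\label{ext}

This chapter is pure comodule algebra. Its results are \ref{low} and \ref{high}; the second is needed only for $n=2p-2$. In this chapter internal degrees are measured in units of $q$. So $a_i$ and $\xi_i$ have degree $[i]=1+p+\dots+p^{i-1}$, which is $1$ mod $p$ for $i\ge1$. A subscript $e$ denotes maps raising internal degree by $e$.

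\section{The groups $\Ext^0$ and $\Ext^1$}

\begin{Proposition}\label{low}
For $0\le l\le p-1$ one has $\Hom_P(U,S^lV)_0=0$. The group $\Ext^1_P(U,S^lV)_0$ is zero for $1\le l\le p-1$, and is $\FF_p$, generated by $h$, for $l=0$.
\end{Proposition}

\begin{proof}
Filtering $U$ by degree, we see that these groups are built from $H^0(P;S^lV)$ and $H^1(P;S^lV)$ in the degrees $[i]$, $i\ge1$. The substitution $a_0\mapsto1$, $a_j\mapsto\xi_j$ identifies $S^lV$ with the subcomodule $P_{\le l}\subset P$ of polynomials of degree at most $l$. Hence in positive degrees $H^0=0$ and $H^1=\Prim(P/P_{\le l})$.

Let $g\in P$ have degree $[i]$ and satisfy $\Delta g-1\ox g\in P\ox P_{\le l}$. Taking the coefficient of $\xi_j$ in the left factor gives $\partial g/\partial\xi_j\in P_{\le l}$ for all $j$. Write $g=\sum g_d$ according to polynomial degree. Only $d\equiv1$ mod $p$ occur. If $d>1$ then $d-1\ge p>l$, so all partial derivatives of $g_d$ vanish, and Euler's identity gives $g_d=d\,g_d=0$. Thus $g$ is a multiple of $\xi_i$.

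For $l\ge1$ such a $g$ lies in $P_{\le l}$. For $l=0$ it is a nonzero primitive only if $i=1$. Finally $h\ne0$, since \eqref{hseq} does not split.
\end{proof}

We write $T^a_e(M)=\Ext^a_P(V,M)_e$. The long exact sequence of \eqref{hseq} and the case $l=0$ give
\begin{equation}\label{tail}
T^0_0(\FF_p)=T^1_0(\FF_p)=0.
\end{equation}

\section{Descent along the Frobenius map}

Let $M$ be a tensor product of factors $\Lambda^\rho V$, $V$, $U$. By \eqref{hseq}, $V$ has a filtration with quotients $\FF_p$ and $U$, and $\Lambda^\rho V$ has one with quotients $\Lambda^{\rho-1}U$ and $\Lambda^\rho U$. So $M$ has a finite filtration with quotients $F(U)$, where each $F$ is a tensor product of exterior powers. Let $c$ be the polynomial degree of $F$.

The \emph{descendants} of $T^a_e(M)$ are the groups
\begin{equation}\label{desc}
T^{a-x-2y}_{e'}\bigl(F(V)\ox\Lambda^xV\ox S^yU\bigr),\qquad x,y\ge0,\quad pe'=e+1-c-x,
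\end{equation}
where $F$ runs through these quotients and $e'$ is an integer.

\begin{Lemma}\label{frob}
If $H^a(P;M)_e$ and all descendants of $T^a_e(M)$ vanish, then $T^a_e(M)=0$. If $M$ has a distinguished tensor factor $V$, one may omit the descendants in which this factor contributes $U$ and $x=0$, and those in which it contributes $\FF_p$ and $x=1$.
\end{Lemma}

\begin{proof}
By \eqref{hseq} it suffices to show that $\Ext_P^a(U,M)_e=0$. Let $P'=\FF_p[\xi_1^p,\xi_2^p,\dots]$ and $J=P/\!/P'$. Since $U$ is a $P'$-comodule,
$$
\Ext_P(U,M)=\Ext_{P'}(U,\RG(J;M)).
$$
The Hopf algebra $J=\FF_p[\xi_i]/(\xi_i^p)$ is primitively generated, and the boundary map of \eqref{hseq} identifies $U$ with $H^1(J)$. Hence, by \cite[I.4.27]{Jantzen},
$$
H^*(J)=\Lambda^*U\ox S^*(U^{(1)})
$$
as a $P'$-comodule algebra, with $U^{(1)}$ in cohomological degree $2$. Therefore $\RG(J;M)$ is built by extensions from the comodules $F(U)\ox\Lambda^xU\ox S^y(U^{(1)})$, placed in cohomological degree $x+2y$.

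Under the Frobenius isomorphism $P\cong P'$, the comodule $V$ corresponds to $U$, with degree $i$ going to $pi+1$. Likewise $U$ corresponds to $U^{(1)}$, with degree $i$ going to $pi$. This turns the contributions of the pieces into \eqref{desc}.

For the last statement, the boundary map $H^*(J;U)\to H^{*+1}(J)$ is the multiplication
$$
U\ox\Lambda^xU\ox S^y(U^{(1)})\to\Lambda^{x+1}U\ox S^y(U^{(1)}).
$$
It is onto, and it is bijective for $x=0$. So $H^*(J;V)$ is built from the $S^y(U^{(1)})$ and the kernels for $x\ge1$. Resolving each kernel by the displayed map shows that $\RG(J;V)$ is built from the pieces which were not omitted. Now tensor with the filtration quotients of the other factors.
\end{proof}

Below we use freely that $\Lambda^x$ and $S^x$ are direct summands of the $x$-th tensor power when $x<p$.

\section{The group $\Ext^{2p-1}$}

\begin{Lemma}\label{carry}
Let $\rho\ge1$ and $d,r\ge0$, and suppose that
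$$
a\le p-2,\qquad\rho+d+r\ge p,\qquad a+d+r+\max(0,\rho-p+1)\le p .
$$
Then $T^a_{-1}(\Lambda^\rho V\ox V^{\ox d}\ox U^{\ox r})=0$.
\end{Lemma}

\begin{proof}
First let $\rho\le p-1$. We induct on $a$ and, for fixed $a$, on $\rho+d+2r$. The group $H^a(P;-)_{-1}$ is zero. In a descendant, $c+x$ is divisible by $p$ and is at most $\rho+d+r+a<2p$.

If $c+x=0$, then $\rho=1$ and $r=0$. So $d\ge p-1$, hence $a\le1$ and $y=0$. This descendant vanishes by \eqref{tail}.

If $c+x=p$, the descendant is a summand of
$$
T^{a-x-2y}_{-1}\bigl(\Lambda^{\rho'}V\ox V^{\ox(d'+x)}\ox U^{\ox y}\bigr),
$$
where $\rho'\in\{\rho-1,\rho\}$, $d'\le d+r$ and $\rho'+d'+x=p$. If $\rho'=0$, regard one factor $V$ as $\Lambda^1V$. The hypotheses hold again, because
$$
(a-x-2y)+(d'+x)+y\le a+d+r.
$$
Unless $x=y=0$, the value of $a$ has decreased. If $x=y=0$, the new value of $\rho+d+2r$ is $p$. This is a decrease unless $r=0$ and $\rho+d=p$. In that case $d\ge1$, every factor $V$ contributes $U$, and the descendant may be omitted by \ref{frob}.

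For $\rho\ge p$ we induct on $\rho$, using the exact Koszul complex
$$
0\to\Lambda^\rho V\to\Lambda^{\rho-1}V\ox V\to\Lambda^{\rho-2}V\ox S^2V\to\cdots.
$$
It reduces the claim for $(a,\rho,d)$ to the claims for $(a-i,\rho-1-i,d+i+1)$ with $0\le i\le a$. These triples satisfy the hypotheses.
\end{proof}

\begin{Proposition}\label{high}
$\Ext^{2p-1}_P(V,\FF_p)_1=0$.
\end{Proposition}

\begin{proof}
We apply \ref{frob} four times. Each time the group $H^a(P;M)_e$ is zero for degree reasons.

(i) \emph{$T^a_0(U^{\ox r})=0$ if $r\ge2$ and $a+2r\le2p+1$.} In a descendant $r+x\equiv1$ mod $p$, which forces $x=p+1-r$. The descendants are therefore
$$
T^{a'}_{-1}(\Lambda^{p+1-r}V\ox V^{\ox r}\ox S^yU),\qquad a'\le p-r-2y.
$$
They vanish by \ref{carry}.

(ii) \emph{$T^a_0(V)=0$ for $1\le a\le2p-3$.} The descendants with $c+x=1$ may be omitted. The remaining ones are
$$
T_{-1}^{a-p-2y}(V\ox\Lambda^pV\ox S^yU)\quad\text{and}\quad T_{-1}^{a-p-1-2y}(\Lambda^{p+1}V\ox S^yU).
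$$
They vanish by \ref{carry}.

(iii) \emph{$T^a_0(U)=0$ for odd $a\le2p-3$.} The descendants with $x=p$ were treated in (ii). The others are $T^{a-2y}_0(V\ox S^yU)$. For $y=0$ use (ii). For $y\ge1$ filter $V$ by \eqref{hseq}. All the resulting groups vanish by (i), except for $T^{a-2}_0(U)$, which vanishes by induction on $a$.

(iv) The descendants of $T^{2p-1}_1(\FF_p)$ are
$$
T_{-1}^{p-3-2y}(\Lambda^{p+2}V\ox S^yU)\quad\text{and}\quad T_0^{2p-3-2y}(\Lambda^2V\ox S^yU).
$$
The first kind vanish by \ref{carry}. For the second kind, filter $\Lambda^2V$ with quotients $U$ and $\Lambda^2U$. All the resulting groups vanish by (i), except for $T_0^{2p-3}(U)$, which vanishes by (iii).
\end{proof}

\chapter{Existence and uniqueness of realizations}\label{exun}

We compute the spectra $\fD_m$ in the degrees which matter, and deduce that realizations are classified by $\delta$. Throughout this chapter $n\le q$.

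\section{The cotangent complex of a symmetric algebra}

Let $O$ be a commutative $\FF_p$-algebra, $W$ a free $O$-module, and $G=\Sym_OW$. Put $\L=L_{G/O}\ox_GO$. It splits as $\bigoplus_{k\ge1}\L_k$ according to polynomial degree. Let $d:G\to\L$ be the canonical derivation.

\begin{Lemma}\label{cot}
The following hold naturally in $O$ and $W$.
\begin{enumerate}
\item $L_{G/O}\simeq G\ox_O\L$, and the universal derivation is $(1\ox d)\Delta$.
\item $\L_k$ is $(2k-2)$-connective, and it is zero unless $k$ is a power of $p$.
\item $\L_1=W$, and $\L_p$ is the cofibre of $C_*(\Sigma_p;W^{\ox p})\to S^pW$. The map $d:S^pW\to\L_p$ is the canonical map to the cofibre.
\end{enumerate}
\end{Lemma}

\begin{proof}
The derivation $(1\ox d)\Delta$ defines a map $L_{G/O}\to G\ox_O\L$. It is an equivalence after applying $-\ox_GO$, and hence an equivalence by induction on polynomial degree. This proves (1).

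The complex $\L$ is the colimit over $m$ of the $m$-fold desuspensions of the reduced $m$-fold bar constructions of $G$; see \cite{BM1}. The homology of the double bar construction is a divided power algebra on $\Sigma^2W$, so its part of polynomial degree $k$ is $2k$-connective. By induction, the corresponding part of the $m$-fold bar construction is $(2k+m-2)$-connective. This gives the connectivity in (2).

Since $\Sym$ takes sums to tensor products, $\L_k$ is an additive functor of $W$. It also commutes with base change, so we may test its vanishing on $O=W=\overline\FF_p$. A scalar $\lambda$ acts on the bar constructions, and hence on $\L_k$, by $\lambda^k$. If $\L_k\ne0$, then $\lambda\mapsto\lambda^k$ is additive, so $k$ is a power of $p$.

For (3), the free $E_\infty$-algebra on $W$ maps to $G$ by an equivalence in polynomial degrees less than $p$. So in degree $p$ the relative cotangent complex is the cofibre of this map. The indecomposables of the free algebra are $W$, in degree $1$.
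\end{proof}

\section{The groups of derivations}

Let $\ph:BP\to Y'$ be a ring map with $Y'$ admissible, possibly the identity. Put $B'=B(Y')$ and $G'=B'/\tau$.

\begin{Proposition}\label{der}
\begin{enumerate}
\item For $m\ge2$ one has $\pi_0\fD_m(B')=\pi_{-1}\fD_m(B')=0$.
\item The map $\ph_*:\D_n\to\pi_0\fD_1(B')$ is an isomorphism.
\item $\D_n=0$ for $n\le p-2$, and $\D_n$ has at most $p$ elements for $n\le q$.
\item The group $\D_{p-1}$ is generated by $\tau^{p-2}$ times a derivation $G\to\Sigma^{q+1}\th G$ which induces $\partial$ on $\Tot G$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Filter $B'$ by powers of $\tau$, with quotients $\tau^jG'$ for $0\le j<n$. By base change, a derivation of $B$ over $K$ with values in a $G$-module is the same as a derivation of $G$ over $\ZZ_{(p)}$. Consider the cofibre sequence
$$
G\ox_OL_{O/\ZZ_{(p)}}\to L_{G/\ZZ_{(p)}}\to G\ox_O\L,
$$
where $O=O^\bullet$ and $\L$ is formed with $W=V^\bullet$.

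The part of $\th^m\tau^jG'$ in Rees degree $k$ is $G'_{k+j-qm}$. The complex $L_{O/\ZZ_{(p)}}$ lies in Rees degree $0$, and $j<q$, so it contributes nothing. Thus $\fD_m(B')$ has a finite filtration whose quotients are the products over $k$ of the spectra
\begin{equation}\label{pieces}
\Map_O\bigl(\L_k,\Sigma^{qm+1}G'_{k+j-qm}\bigr),\qquad0\le j<n,
\end{equation}
with the stem shifted by $qm$. By \ref{cot}(2), such a spectrum can have homotopy in a degree $\ge-1$ only if $k$ is a power of $p$ and
$$
qm-j\le k\le m(p-1)+2.
$$

Recall that $j\le q-1$. For $m\ge3$ this interval is empty. For $m=2$ it is contained in $\{2p-1,2p\}$, which contains no power of $p$. This proves (1).

For $m=1$ only $k=1$ and $k=p$ remain. By \ref{cot}(3) and \ref{cart}(1), the complexes $\L_1$ and $\L_p$ come from complexes of comodules. So by \ref{cart}(2) the corresponding spectra \eqref{pieces} do not depend on $Y'$, and (2) follows from the five lemma.

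The case $k=1$ occurs only for $j=q-1$. Then $\pi_0$ of \eqref{pieces} is the group of \ref{high}, which is zero.

The case $k=p$ occurs only for $j\ge p-2$. Put $l=j-p+2$, so that $0\le l\le p-1$. By \eqref{sigmap}, the homology of $\L_p$ vanishes below degree $q$ and comes from $V^{(1)}$ in degrees $q$ and $q+1$. Hence $\pi_0$ of \eqref{pieces} lies in an exact sequence
$$
0\to\Ext_P^1(U,S^lV)_0\to\pi_0\to\Hom_P(U,S^lV)_0.
$$
By \ref{low} this group is $\FF_p$ for $j=p-2$ and zero otherwise. This proves (3).

For $j=p-2$ the generator is the composite of the truncation $\L_p\to V^{(1)}[q]$ with $h$. By \ref{cot}(3), the composite $S^pV\to\L_p\to V^{(1)}[q]$ is $\pm\kappa$. Now \ref{cot}(1) identifies the underlying map of the derivation with the composite in \ref{partial}, up to sign. This proves (4).
\end{proof}

\section{The equations for a realization}\label{equations}

Fix a $\Sigma$-free $E_\infty$-operad of chain complexes, for instance the Barratt--Eccles operad \cite{BF}. Let $(\tilde B,D_0)\to B$ be a cell resolution of $B$ as a cosimplicial bigraded $K$-algebra over this operad. We take it in homological degrees $i\ge0$ and with $u\ge0$.

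The complex of $K$-linear derivations of $\tilde B$ which commute with the cosimplicial operators computes maps from $L_{B/K}$ to $B$. Say that such a derivation has \emph{type $m$} if it changes $(i,u,k)$ by $(-qm-1,m,-qm)$. Then $\pi_0\fD_m(B)$ is the group of cocycles of type $m$ modulo coboundaries.

\begin{Theorem}[Existence]\label{exist}
Let $D_1$ be a cocycle of type $1$. The equations
\begin{equation}\label{mc}
[D_0,D_m]=-\sum_{0<i<m}D_iD_{m-i}\qquad(m\ge2)
\end{equation}
can be solved successively for derivations $D_m$ of type $m$, whatever solutions were chosen earlier. Graded by $t=i+qu$ and $w=k+qu$, the algebra
$$
R=(\tilde B,\,D_0+D_1+D_2+\cdots)
$$
is a realization of $B$ with $\delta(R)=[D_1]$.
\end{Theorem}

\begin{proof}
Suppose that \eqref{mc} holds below $m$, and put $D_{<m}=D_0+\dots+D_{m-1}$. The sum on the right of \eqref{mc} is the lowest possibly nonzero component of the derivation $D_{<m}^2$. It is a cocycle, because $D_{<m}^2$ commutes with $D_{<m}$. Its class lies in $\pi_{-1}\fD_m(B)$, which is zero by \ref{der}(1). So $D_m$ exists.

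The sum $\sum D_m$ is locally finite because $i\ge0$. It lowers $t$ by $1$, preserves $w$, and has square zero. Filtering by $u$ shows that $\pi_*R=B$ and that this filtration is the Whitehead filtration. So $WR=(\tilde B[\th],\sum\th^mD_m)$. Its reduction mod $\th^2$ is the square zero extension given by $D_1$.
\end{proof}

\begin{Theorem}[Uniqueness]\label{unique}
Let $R$ and $R'$ be realizations of $B$ and $B'$ with $\ph_*\delta(R)=\ph^*\delta(R')$ in $\pi_0\fD_1(B')$. Then $\ph$ is induced by a map of cosimplicial $E_\infty$-algebras $R\to R'$ over $K$. In particular, $\delta$ is a bijection from the equivalence classes of realizations of $B$ to $\D_n$.
\end{Theorem}

\begin{proof}
We construct a $K[\th]$-algebra map $WR\to WR'$ along the Postnikov tower of the target. Put $N=\Sigma^{q+1}\th B'$. The augmentation $K[\th]\to K$ splits the transitivity sequence, so
$$
\Der_{K[\th]}(B,N)\simeq\Der_K(B,N)\oplus\Der_{K[\th]}(K,N).
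$$
The extensions $WR/\th^2$ and $WR'/\th^2$ define two classes in $\pi_0$ of the left side. Their first components agree by hypothesis.

The complex $L_{K/K[\th]}$ is $(q+1)$-connective, with lowest homotopy group $K\th$. So the second component of each class only records the image of $\th$ in $\pi_q$, and these agree too. Hence $\ph$ lifts to a map $WR/\th^2\to WR'/\th^2$.

For $m\ge2$, the obstruction to lifting $WR\to WR'/\th^m$ to $WR'/\th^{m+1}$ lies in
$$
\pi_0\Der_{K[\th]}(WR,\Sigma^{qm+1}\th^mB')=\pi_0\fD_m(B').
$$
This group is zero by \ref{der}(1). In the limit we obtain $WR\to WR'$, and hence $R\to R'$. The last statement follows by taking $\ph$ to be the identity and using \ref{exist}.
\end{proof}

\begin{Corollary}\label{rescale}
All realizations of $B$ with $\delta\ne0$ are equivalent as cosimplicial $E_\infty$-algebras over $K$.
\end{Corollary}

\begin{proof}
Let $\lambda\in\ZZ_{(p)}^\times$. Multiplication by $\lambda^u$ is an isomorphism from $(\tilde B,\sum D_m)$ to $(\tilde B,\sum\lambda^mD_m)$, and the latter has invariant $\lambda[D_1]$. Now use \ref{der}(3) and \ref{unique}.
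\end{proof}

\chapter{Computation of the $\E_{2p-1}$-term of the Adams spectral sequence}\label{adams}

We show that the Adams filtration gives rise to a realization, and we detect its invariant by a power operation. Then we derive the formul\ae\ for $d_r$, $r\le p-1$, and discuss the limits of the results.

\section{The Adams filtered sphere}

For a spectrum $X$ let $\Gamma X$ be the filtered spectrum
$$
(\Gamma X)_w=\Tot\tau_{\ge w}\bigl(X\ox H\FF_p^{\ox(\bullet+1)}\bigr).
$$
The functor $\Gamma$ is lax symmetric monoidal. It takes values in graded modules over $\Sph[\tau]$, where $\tau$ has weight $-1$. It is the filtered form of the synthetic analogue of \cite{Pst}. We write $\pi_{t,w}$ for $\pi_t$ of the part of weight $w$.

We use the following known facts for connective $X$ of finite type; see \cite[6.3]{Levine} and \cite[9.19]{BHS}.
\begin{itemize}
\item The spectrum $(\Gamma X/\tau)_w$ is the cobar complex of $H_*X$ in internal degree $w$, so $\pi_{t,w}(\Gamma X/\tau)=\Ext_{\A_*}^{w-t,w}(\FF_p,H_*X)$.
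\item The spectral sequence of the tower $\Gamma X/\tau^m$ is the Adams spectral sequence, up to sign conventions.
\item One has $(\Gamma X)_w=X^\wedge_p$ for $w\le0$. The image of $\pi_{t,w}\Gamma X$ in $\pi_tX^\wedge_p$ is the subgroup of Adams filtration at least $w-t$. This map is injective if the spectral sequence collapses.
\end{itemize}

Let $n\le q$. In internal degrees less than $q$, the group $\Ext_{\A_*}(\FF_p,\FF_p)$ is spanned by the powers of $a_0$. So the weight $0$ part of $\Gamma\Sph/\tau^n$ is a discrete ring. This makes $\Gamma\Sph/\tau^n$ an $E_\infty$-algebra over $\ZZ_{(p)}\ox\Sph[\tau]/\tau^n=K$.

\begin{Theorem}\label{main}
Let $p$ be odd and $1\le n\le2p-2$.
\begin{enumerate}
\item The group $\D_n$ is zero for $n\le p-2$ and has order $p$ for $n\ge p-1$.
\item Let $R$ be a realization of $B$, assumed not to be formal if $n\ge p-1$. Then $\Tot R\simeq\Gamma\Sph/\tau^n$ as $E_\infty$-algebras over $K$. The spectral sequence of $R$ is isomorphic to the Adams spectral sequence of the sphere, including the differentials $d_2,\dots,d_n$ and the term $\E_{n+1}$.
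\item For $n\ge p-1$, the graded $E_\infty$-ring $\Gamma\Sph/\tau^n$ is not equivalent to $\Tot B$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}
Take $n=2p-2$, let $D_1$ be any cocycle of type $1$ which is not a coboundary, and solve \eqref{mc}. Then the total complex of $(\tilde B,\sum D_m)$, filtered by the powers of $\tau$, computes all Adams differentials $d_r$ with $r\le2p-2$ and the term $\E_{2p-1}$.
\end{Corollary}

The proof uses two lemmas. The first supplies a commutative substitute for $BP$.

\begin{Lemma}\label{E}
There is an admissible $E_\infty$-ring $E$ with a homotopy ring map $\ph:BP\to E$.
\end{Lemma}

\begin{proof}
The Adams splitting \cite[Lecture 4]{Adams} gives an equivalence of infinite loop spaces $BU_{(p)}\simeq W_1\times\dots\times W_{p-1}$, where the homotopy of $W_j$ lies in degrees congruent to $2j$ mod $q$. The indecomposables of $H_{2i}(BU;\ZZ_{(p)})$ are free of rank one, and the splitting idempotents act on them as they do on $\pi_{2i}$. So $H_*W_j$ is generated as an algebra in degrees congruent to $2j$ mod $q$.

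The $p$-local Thom spectra $MW_j$ are $E_\infty$-rings whose tensor product is $MU_{(p)}$. Put $E=MW_{p-1}$. Its homology lies in degrees divisible by $q$. The Thom map $H_*MU\to P$ is onto, and for degree reasons it kills the generators of $H_*MW_j$ for $j<p-1$. Hence $H_*E\to P$ is onto and $E$ is admissible. In particular $\pi_*E$ is even, so $E$ is complex orientable, and this gives $\ph$.
\end{proof}

\begin{Lemma}\label{power}
Statement $(3)$ of \ref{main} holds.
\end{Lemma}

\begin{proof}
By the Kahn--Priddy theorem there is a class $\iota\in\pi_{2p-3}\Sigma^\infty BC_p$ whose transfer is $\alpha_1$. For a graded $E_\infty$-ring $C$ and $x\in\pi_{0,1}C$, let $\theta(x)\in\pi_{2p-3,p}C$ be the image of $\iota$ under the total $p$-th power of $x$. This operation is natural.

Let $x\in\pi_{0,1}\Gamma\Sph$ lift $p\in\pi_0\Sph$. The total power of $p$ is represented by the $C_p$-set $\{1,\dots,p\}^p$, which has $p$ fixed points and $p^{p-1}-1$ free orbits. Hence $\theta(x)$ maps to $(p^{p-1}-1)\alpha_1=-\alpha_1$ in $\pi_{2p-3}\Sph$. If $\theta(x)$ were divisible by $\tau^n$, then $\alpha_1$ would have Adams filtration at least $p+n-(2p-3)\ge2$, which is false. So $\theta$ is nonzero on $\Gamma\Sph/\tau^n$.

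On the other hand, the normalized cobar complex in stem $t$ vanishes in cohomological degrees above $t/q$. So every element of $\pi_{0,1}\Tot B$ comes from a cosimplicially constant element of $B$ in stem $0$. It is therefore the image of $y$ under an $E_\infty$-map $\ZZ[y]\to\Tot B$. Since $\ZZ[y]$ is discrete, $\theta$ vanishes on $\Tot B$.
\end{proof}

\begin{proof}[Proof of \ref{main}]
Put $R'=\Gamma(E^{\ox(\bullet+1)})/\tau^n$. This is a cosimplicial $E_\infty$-algebra over $\Gamma\Sph/\tau^n$, and hence over $K$. The Adams spectral sequences of the $E^{\ox(s+1)}$ collapse, so $R'$ is a realization of $B'=B(E)$.

For $m\le n$ we have $R'\ox_KK_m=\Gamma(E^{\ox(\bullet+1)})/\tau^m$, and the map
$$
\Gamma\Sph/\tau^m\to\Tot(R'\ox_KK_m)
$$
is an equivalence. Indeed, it suffices to check this for $m=1$. There it holds because $H_*(E^{\ox(\bullet+1)})$ is a resolution of the comodule $\FF_p$. So the spectral sequence of $R'$ is the Adams spectral sequence.

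By \ref{der}(2) and \ref{exist} there is a realization $R_0$ of $B$ with $\ph_*\delta(R_0)=\ph^*\delta(R')$. By \ref{unique} there is a map $R_0\to R'$ inducing $\ph$. In each weight both objects have homology in a bounded range of degrees. So \ref{cart}(3) shows that
$$
\Tot(R_0\ox_KK_m)\to\Tot(R'\ox_KK_m)
$$
is an equivalence for all $m\le n$. This proves (2) for $R_0$.

If $n\le p-2$, then $\D_n=0$ by \ref{der}(3), and every realization is equivalent to $R_0$. If $n\ge p-1$, then $R_0$ is not formal by \ref{power}. So $\delta(R_0)\ne0$, and \ref{der}(3) gives (1). A realization $R$ which is not formal has $\delta(R)\ne0$ by \ref{unique}, so (2) follows from \ref{rescale}.
\end{proof}

\section{The differentials $d_r$ for $r\le p-1$}

\begin{Theorem}\label{formula}
There is a multiplicative identification of the Adams $\E_2$-term of the sphere with $\Ext_P(\FF_p,Q)$ under which $d_r=d_r^\alg$ for $2\le r\le p-2$. The two terms $\E_{p-1}$ therefore agree. If $x\in\Ext_P(\FF_p,Q)$ survives to $\E_{p-1}$, then so does $\partial x$, and
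$$
d_{p-1}[x]=d_{p-1}^\alg[x]+[\partial x].
$$
\end{Theorem}

\begin{proof}
Take $n=p-1$. By \ref{der}(4) and \ref{main}(1), a generator of $\D_{p-1}$ is represented by $D_1=\tau^{p-2}D'$, where $D'$ is a derivation of $\tilde B/\tau$ which induces $\partial$. Since $2(p-2)\ge n$, we have $D_1^2=0$. So we may take $D_m=0$ for $m\ge2$, and \ref{main} applies to $R=(\tilde B,D_0+\tau^{p-2}D')$.

Modulo $\tau^{p-2}$ this is the formal realization, which gives the first statement. Now lift a cycle from $C_{p-2}$ to $C_{p-1}$ and apply the total differential. The result is its boundary in the formal realization, plus $\tau^{p-2}D'$ applied to its reduction mod $\tau$. This is the stated formula. The class $\partial x$ survives because it is the difference of two classes which do.
\end{proof}

\begin{Theorem}\label{spectra}
Let $X$ be a connective spectrum of finite type such that $H_*(X;\ZZ_{(p)})$ is free and lies in degrees divisible by $q$. Then the formul\ae\ of \ref{formula} hold for the Adams spectral sequence of $X$, with $\E_2=\Ext_P(\FF_p,H_*X\ox Q)$.

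More generally, let $n\le2p-2$ and let $B_X$ be the truncated Rees module of the cobar construction of $BP_*X$. Apply \ref{exist} to the square zero algebra $B\oplus B_X$, with a further grading $\epsilon$ in which $B_X$ has degree $1$. Choose $[D_1]\ne0$ if $n\ge p-1$. Then the part with $\epsilon=1$ computes the Adams spectral sequence of $X$ through $\E_{n+1}$.
\end{Theorem}

\begin{proof}
Repeat the argument with the trivial square zero extension $\Sph\oplus X$ in place of $\Sph$, and with all maps preserving $\epsilon$. The ring $O$ is replaced by $O\oplus(H_*X)^\bullet$. This still lies in Rees degree $0$, so its cotangent complex again contributes nothing in \ref{der}.

The algebra $G$ and the complex $\L$ are extended from $O$. So $\L$ is generated in degree $\epsilon=0$, and the spectra \eqref{pieces} are unchanged. Hence \ref{der}, \ref{exist}, \ref{unique} and \ref{rescale} hold as before. The nonvanishing of the topological invariant is detected in degree $\epsilon=0$ by \ref{power}.
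\end{proof}

\section{The limits of the range}

\begin{Proposition}
For $n\ge2p-1$ the ring $\Gamma\Sph/\tau^n$ is not a $\ZZ$-algebra. In particular \ref{main}$(2)$ fails for every realization.
\end{Proposition}

\begin{proof}
The unit of a $\ZZ$-algebra factors through $H\ZZ$ and so kills $\alpha_1$. If $\alpha_1\in\pi_{2p-3,0}\Gamma\Sph$ were divisible by $\tau^n$, it would have Adams filtration at least $n-(2p-3)\ge2$.
\end{proof}

By \ref{main}(3), the formal model fails as a ring from $n=p-1$ on. For $p=3$ the failure can be seen in a differential. Let $V(1)$ be the Smith--Toda complex, with $BP_*V(1)=BP_*/(3,v_1)$. Its Adams and algebraic Novikov spectral sequences both have $\E_2=\Ext_P(\FF_3,Q/(a_0,a_1))$.

\begin{Proposition}\label{v1}
Let $p=3$. The class $a_2^3$ is a permanent cycle in the algebraic Novikov spectral sequence of $V(1)$, but $d_2(a_2^3)\ne0$ in the Adams spectral sequence.
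\end{Proposition}

\begin{proof}
The first statement holds because $v_2^3$ is invariant mod $(3,v_1)$.

For the second we use the Adams--Novikov differential $d_5(\beta_4)=\pm\alpha_1\beta_1^2\beta_{3/3}$ for the sphere \cite[Table A3.4]{Ravenel}. We also use that $\alpha_1,\beta_1,\beta_{3/3}$ reduce mod $I$ to $h_0,b_0,b_1\in H^*(P)$, up to sign \cite[9.4]{MRW}.

The class $\beta_4$ is the double boundary of $v_2^4$. Since $\eta_Rv_2\equiv v_2+v_1t_1^3-v_1^3t_1$ mod $3$, the first boundary is $v_2^3t_1^3$ modulo $(3,v_1^2)$. Computing the differential of a lift modulo $(9,v_1)$ shows that $\beta_4$ maps to $\pm v_2^3\beta_1$ in the Adams--Novikov $\E_2$-term of $V(1)$. Let $z\in H^{5,52}(P)$ be the reduction of $d_5(v_2^3)$ mod $I$. By naturality,
$$
b_0z=\pm h_0b_0^2b_1 .
$$
This product is nonzero in $H^{7,64}(P)$. Indeed, the May $\E_1$-term for $P$ \cite[3.2.5]{Ravenel} in bidegree $(6,64)$ is spanned by the permanent cycles $h_0h_1b_0b_1$ and $h_0h_2b_0^2$. So $z\ne0$.

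Now let $Z^\bullet=BP^{\ox(\bullet+1)}\ox V(1)$, using an associative structure on $BP$ \cite{BM2}. The Adams spectral sequence of each $Z^s$ collapses, and its Adams filtration is the $I$-adic one. Consider the Bousfield--Kan spectral sequences of
$$
Z^\bullet\longleftarrow(\Gamma Z^\bullet)_{51}\longrightarrow(\Gamma Z^\bullet/\tau^2)_{51},
$$
where the left term is understood to be $3$-completed. In all three, $\E_2=\E_5$ by sparseness.

The class $v_2^3\in F^3\pi_{48}Z^0$ comes from the middle term. On $\pi_{52}$ the left map is an isomorphism and the right map is reduction mod $I$. Hence $d_5(v_2^3)=z\ne0$ in the spectral sequence on the right.

If the Adams differential $d_2(a_2^3)$ were zero, then $a_2^3$ would lift to $\pi_{48,51}(\Gamma V(1)/\tau^2)$. Since $F^4\pi_{48}Z^0=0$, the lift would map to $v_2^3$. This class would then be a permanent cycle on the right, a contradiction.
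\end{proof}

\begin{Remark}
The differential in \ref{v1} lowers $k$ from $3$ to $0$, since the summand with $k=4$ is zero in its stem. So for $p=3$ the differential $d_2$ is not homogeneous with respect to the number of Bocksteins. In \cite{BJ} the invariants $L$ and $S$ are taken to be zero for every odd $p$, which makes the equations for the multiplication map homogeneous. This suggests that a correction term is needed there when $p=3$. None of our proofs depends on that description.

For $p\ge5$ we have not exhibited a class in the Adams spectral sequence of a spectrum on which $\partial$ is nonzero. For these primes the optimality of the bound $p-2$ is proved only in the multiplicative form \ref{main}(3).
\end{Remark}

\backmatter

\begin{thebibliography}{99}
\bibitem{Adams} J. F. Adams, \emph{Lectures on generalised cohomology}, Lecture Notes in Math. 99, Springer, 1969, 1--138.
\bibitem{BJM} J. F. Baer, M. Johnson and P. Marek, \emph{Stable comodule deformations and the synthetic Adams--Novikov spectral sequence}, arXiv:2402.14274.
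\bibitem{BM1} M. Basterra and M. A. Mandell, \emph{Homology and cohomology of $E_n$ ring spectra}, Algebr. Geom. Topol. 11 (2011).
\bibitem{BM2} M. Basterra and M. A. Mandell, \emph{The multiplication on $BP$}, J. Topol. 6 (2013).
\bibitem{Baues} H.-J. Baues, \emph{The algebra of secondary cohomology operations}, Progr. Math. 247, Birkh\"auser, 2006.
\bibitem{BJ} H.-J. Baues and M. Jibladze, \emph{Dualization of the Hopf algebra of secondary cohomology operations and the Adams spectral sequence}, arXiv:0809.2627.
\bibitem{BF} C. Berger and B. Fresse, \emph{Combinatorial operad actions on cochains}, Math. Proc. Cambridge Philos. Soc. 137 (2004).
\bibitem{BHS} R. Burklund, J. Hahn and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023).
\bibitem{Chua} D. Chua, \emph{The $E_3$ page of the Adams spectral sequence}, arXiv:2105.07628.
\bibitem{GWX} B. Gheorghe, G. Wang and Z. Xu, \emph{The special fiber of the motivic deformation of the stable homotopy category is algebraic}, Acta Math. 226 (2021).
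\bibitem{HS} S. Halperin and J. Stasheff, \emph{Obstructions to homotopy equivalences}, Adv. Math. 32 (1979).
\bibitem{Jantzen} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem{Levine} M. Levine, \emph{The Adams--Novikov spectral sequence and Voevodsky's slice tower}, Geom. Topol. 19 (2015).
\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem{Miller} H. R. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra 20 (1981).
\bibitem{MRW} H. R. Miller, D. C. Ravenel and W. S. Wilson, \emph{Periodic phenomena in the Adams--Novikov spectral sequence}, Ann. of Math. 106 (1977).
\bibitem{Nassau} C. Nassau, \emph{On the secondary Steenrod algebra}, New York J. Math. 18 (2012); arXiv:1011.2471.
\bibitem{PP} I. Patchkoria and P. Pstr\k{a}gowski, \emph{Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.
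\bibitem{Pst} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).
\bibitem{PV} P. Pstr\k{a}gowski and P. VanKoughnett, \emph{Abstract Goerss--Hopkins theory}, Adv. Math. 395 (2022).
\bibitem{Ravenel} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, 2nd ed., AMS Chelsea, 2004.
\bibitem{WZ} X. Wang and Y. Zhang, \emph{A correspondence between higher Adams differentials and higher algebraic Novikov differentials at odd primes}, arXiv:2305.12630.
\end{thebibliography}

\end{document}
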